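\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{question}{Question}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Free}{\mathbb{F}}
\newcommand{\Bool}{\mathfrak{B}}
\newcommand{\Enum}{\mathcal{E}}
\DeclareMathOperator{\supp}{supp}

\title{Strongly aperiodic SFTs on groups with large rigid stabilizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider finitely generated groups of homeomorphisms in which no rigid stabilizer is locally finite. We show that such a group admits a strongly aperiodic subshift of finite type exactly when it satisfies Jeandel's necessary condition on the word problem. The condition is often automatic: every finitely generated branch group, and the alternating full group of every infinite minimal subshift, admits such a subshift, however hard its word problem is. The same criterion holds for products of three infinite groups. It yields two groups with isomorphic Cayley graphs, only one of which admits a strongly aperiodic subshift of finite type.
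\end{abstract}

\section{Introduction}

\subsection{Aperiodic subshifts}

A subshift of finite type (SFT) on a group $G$ consists of the colorings of $G$ by a finite alphabet that obey a finite list of local rules. On $\Z$, rules that can be satisfied at all can be satisfied periodically. Berger \cite{Be66} discovered that this fails on $\Z^2$. A nonempty SFT is \emph{strongly aperiodic} if $G$ acts freely on it, and a central problem of the subject is to decide which finitely generated groups have one.

Cohen \cite{Co17} showed that such a group has at most one end. Jeandel \cite{Je15} showed that if it is recursively presented, then its word problem is decidable. This led to the conjecture, recorded for instance in \cite{Bi24}, that an infinite finitely generated group has a strongly aperiodic SFT if and only if it is one-ended and has decidable word problem. The property is known to be invariant under commensurability \cite{CaPe15}, and under quasi-isometry among finitely presented groups \cite{Co17}.

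Strongly aperiodic SFTs have been found on one-ended hyperbolic groups \cite{CoGoRi22} and on the lamplighter group \cite{BaSa24}. Under the assumption of decidable word problem, they have also been found on branch groups and products of three infinite groups \cite{Ba19}, on self-simulable groups such as Thompson's $V$ \cite{BaSaSa21}, and on products of an infinite group with a non-amenable one \cite{BaSaSa23}. A longer list is given in \cite{Bi24}.

\subsection{Word problems and rigid stabilizers}

Jeandel's obstruction also has a form that applies to groups which are not recursively presented. It says that there must be an algorithm which, given any enumeration of the words that are trivial in $G$, enumerates the words that are not. We call this \emph{condition} (J), and state it precisely in Section~\ref{sec:Preliminaries}. It is weaker than decidability of the word problem, and it is natural to ask when it is sufficient.

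We answer this for a large class of groups of dynamical origin. If $G$ acts faithfully on a space $\Omega$, the \emph{rigid stabilizer} of an open set $U$ is the subgroup fixing every point outside $U$. Groups in which all of these are large include branch groups, many iterated monodromy groups, Thompson's groups and topological full groups.

Branch groups are special in this list, because a product of finitely many of their rigid stabilizers has finite index. The other examples can be simple, so that they have no proper subgroups of finite index. They can at the same time be amenable, which rules out self-simulation.

\subsection{Simulation}

Simulation theorems replace a computable list of constraints by a finite one, using additional directions in the group as room for computation. Following Hochman \cite{Ho09}, Aubrun and Sablik, and independently Durand, Romashchenko and Shen, proved the version we need.

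\begin{theorem}[\cite{AuSa13,DuRoSh10}]
\label{thm:Simulation}
If $X \subset A^\Z$ is an effectively closed subshift, then the configurations $(i,j) \mapsto x_i$, for $x \in X$, form a sofic $\Z^2$-subshift.
\end{theorem}

Barbieri \cite{Ba19} transferred this to products of three groups. He combined Toeplitz codings with a method of Jeandel \cite{Je15b} for drawing grids in a product of two infinite groups. Grigorchuk and Salo \cite{GrSa24} then used Barbieri's theorem to construct SFT covers for three actions of the first Grigorchuk group. They cut the space into pieces and observe that, on each piece, the rigid stabilizers of the other pieces act trivially. These idle subgroups supply the directions in which the piece is simulated.

Our proof starts from this observation. In \cite{GrSa24} the pieces are reassembled by induction from a subgroup of finite index, which we do not have. Instead we store data along cosets of small rigid stabilizers, and pass it between cosets of conjugates that commute. (Passing data between conjugate subgroups is also used in \cite{BaSaSa21}, for non-amenable groups.)

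We then need a free action that can be described by looking at a few pieces at a time. We obtain one by ordering $\Omega$ and recording which of two sets has the earlier first point. This is a variant of Uspenskij's space of maximal chains \cite{Us00}. Finally, the SFT is told neither the action on $\Omega$ nor the word problem. It guesses them, and the relations of $G$ expose the guesses that could allow a period.

\subsection{Results}

Our main result is the following.

\begin{theorem}
\label{thm:Main}
Let a finitely generated group $G$ act faithfully by homeomorphisms on a nonempty Hausdorff space. Suppose that no nonempty open set has a locally finite rigid stabilizer. Then $G$ admits a strongly aperiodic SFT if and only if it satisfies \textup{(J)}.
\end{theorem}

The action need not be minimal, expansive or computable. For recursively presented groups, (J) is equivalent to decidability of the word problem, so the conjecture above holds for all recursively presented groups in this class. The proof needs only six subgroups with well-separated supports (Theorem~\ref{thm:Separated}), and so it also applies to wreath products.

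\begin{corollary}
\label{cor:Examples}
Thompson's groups $F$ and $T$, the Basilica group and $\Z \wr \Z$ admit strongly aperiodic SFTs.
\end{corollary}

For $F$ and $T$, this is deduced in \cite{BaSaSa21} from the hypothesis that $F$ is non-amenable. Amenability plays no role in our proof.

In several important cases, no algorithmic hypothesis on the group remains.

\begin{theorem}
\label{thm:Unconditional}
The following groups admit strongly aperiodic SFTs:
\begin{enumerate}
\item[(a)] every finitely generated branch group;
\item[(b)] the alternating full group of every infinite minimal subshift on a finitely generated group;
\item[(c)] every restricted wreath product $L \wr Q$ of infinite finitely generated groups, where $L$ is non-abelian with decidable word problem and $Q$ is arbitrary.
\end{enumerate}
\end{theorem}

Part (a) removes the decidability hypothesis from Barbieri's theorem on branch groups \cite{Ba19}. Part (b) includes the simple amenable groups of \cite{Ma06,JuMo13} and the simple groups of intermediate growth of \cite{Ne18}.

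Uncountably many of Grigorchuk's groups of intermediate growth are branch \cite{Gr84,BaGrSu03}, and only countably many finitely generated groups have decidable word problem. Hence the ``only if'' direction of the conjecture fails even for residually finite groups of intermediate growth.

\begin{remark}
The existence of a group with undecidable word problem and a strongly aperiodic SFT is raised as a possibility in \cite{Bi24}. Bare existence already follows from two earlier results. Groups with exactly two conjugacy classes have strongly aperiodic SFTs \cite{Je15}, and there are uncountably many finitely generated such groups \cite{Os10}. That argument does not apply to the groups considered here.
\end{remark}

The same construction gives the optimal form of Barbieri's theorem on products.

\begin{theorem}
\label{thm:Products}
A direct product of three infinite finitely generated groups admits a strongly aperiodic SFT if and only if it satisfies \textup{(J)}.
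\end{theorem}

We deduce that finite presentability cannot be dropped from Cohen's quasi-isometry theorem.

\begin{theorem}
\label{thm:NotGeometric}
There are two finitely generated solvable groups with isomorphic unlabeled Cayley graphs, exactly one of which admits a strongly aperiodic SFT.
\end{theorem}

We do not obtain a classification of all finitely generated groups, and our method says nothing when the rigid stabilizers are locally finite. The SFTs we construct also involve many arbitrary choices.

\begin{question}
Does every finitely generated branch group admit a minimal strongly aperiodic SFT?
\end{question}

\subsection{Structure of the paper}

Section~\ref{sec:Preliminaries} fixes notation and recalls why (J) is necessary. Section~\ref{sec:Constructions} shows how an SFT can store infinite sequences along cosets and compare them. In Section~\ref{sec:Nonempty} we define an SFT $Y$ and exhibit a point in it. In Section~\ref{sec:Free} we show that $Y$ is free, which proves Theorems~\ref{thm:Main} and~\ref{thm:Products}. Section~\ref{sec:Automatic} treats the examples, and Section~\ref{sec:Geometry} proves Theorem~\ref{thm:NotGeometric}.

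\section{Preliminaries}
\label{sec:Preliminaries}

All actions are left actions, and $0 \in \N$. The group $G$ acts on $A^G$, for a finite alphabet $A$, by $(gx)_h = x_{hg}$. A \emph{local rule} is given by a finite set $D \subset G$ and restricts the symbols on $Dg$, in the same way for every $g \in G$. An \emph{SFT} is the set of configurations obeying finitely many local rules. A subshift is \emph{sofic} if it is a factor of an SFT.

Sofic $\Z^2$-subshifts are closed under products, under automorphisms of $\Z^2$, and under adding local rules. Each is a letter-to-letter image of a \emph{nearest-neighbor} SFT, meaning one whose rules only restrict horizontally and vertically adjacent pairs.

Write $C = \{0,1\}^\N$. A subset of $C$, or of a similar sequence space, is \emph{effectively closed} if its complement is the union of a computably enumerable (c.e.) family of cylinders. By compactness, the emptiness of such a set is semi-decidable, and its coordinate projections are effectively closed.

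We use the following theorem of Seward \cite[Theorem~1.4]{Se14}. \emph{For every infinite finitely generated group $H$, there are a finite set $A \subset H$ and a bijection $\tau : H \to H$, all of whose orbits are infinite, such that $\tau(h) \in Ah$ for all $h$.}

For a finitely generated group $G$, fix an epimorphism $\Free \to G$ from a free group of finite rank, and let $N$ be its kernel. Let $S \subset \Free$ consist of the free generators, their inverses and the identity. We call elements of $\Free$ \emph{words}, and denote a word and its image in $G$ by the same letter.

\begin{definition}
The group $G$ satisfies \textup{(J)} if there is a c.e.\ set $\Enum$ of pairs $(\gamma, D)$, with $\gamma \in \Free$ and $D \subset \Free$ finite, such that
\[ \gamma \notin N \iff (\gamma, D) \in \Enum \mbox{ for some } D \subset N. \]
\end{definition}

In other words, $\Free \setminus N$ is enumeration reducible to $N$. This does not depend on the choice of generators, since words can be translated computably between two generating sets. It holds when $N$ is decidable. When $N$ is c.e., it implies that $N$ is decidable.

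\begin{lemma}[\cite{Je15}]
\label{lem:Necessary}
If a finitely generated group $G$ admits a strongly aperiodic SFT, then it satisfies \textup{(J)}.
\end{lemma}

\begin{proof}
Write the rules of the SFT in terms of words, so that they define an SFT $\tilde Y$ on $\Free$. The points of $\tilde Y$ fixed by $N$ are the lifts of the points of the original SFT. So $\gamma \notin N$ if and only if no point of $\tilde Y$ is fixed by $N \cup \{\gamma\}$. By compactness, this holds if and only if no point is fixed by $D \cup \{\gamma\}$, for some finite $D \subset N$. The last statement asserts that an effectively closed set is empty, so it defines a c.e.\ set of pairs $(\gamma, D)$.
\end{proof}

If $G$ acts on a set $\Omega$, the \emph{support} of an element or a subgroup is the set of points that it moves. In a faithful action, subgroups with disjoint supports commute and intersect trivially.

\begin{definition}
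Let $G$ act faithfully on a set $\Omega$. Subgroups $W_1, \ldots, W_n$ are \emph{separated} if they are infinite and finitely generated, and the sets $S \cdot \supp W_i$ are pairwise disjoint.
\end{definition}

\begin{lemma}
\label{lem:FindSeparated}
A group as in Theorem~\ref{thm:Main} has $n$ separated subgroups for every $n$.
\end{lemma}

\begin{proof}
An isolated point would have trivial rigid stabilizer, so the space has none, and it is infinite. We can therefore choose points $p_1, \ldots, p_n$ one by one, so that the finite sets $Sp_i$ are pairwise disjoint. Choose pairwise disjoint open sets $O_i \supset Sp_i$. The open set $\bigcap_{s \in S} s^{-1}O_i$ contains $p_i$, so its rigid stabilizer has an infinite finitely generated subgroup $W_i$. Then $S \cdot \supp W_i \subset O_i$.
\end{proof}

\section{Two constructions on SFTs}
\label{sec:Constructions}

\subsection{The comparison lemma}

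We store infinite sequences on lines by a Toeplitz coding, as in \cite{Ba19}. Let $\Sigma$ be a finite alphabet and $B_\Sigma = (\{1,2\} \times \Sigma) \cup \{*\}$. We say $x \in B_\Sigma^\Z$ is a \emph{code} if there are a $3$-adic integer $\alpha$ and a sequence $p \in \Sigma^\N$ such that
\[ x_i = (c, p_n) \quad \mbox{whenever } i \equiv \alpha + c3^n \bmod 3^{n+1}, \quad c \in \{1,2\}, \; n \in \N. \]
We call $\alpha$ the \emph{center} and $p$ the \emph{content} of $x$. The \emph{digit} of the symbol $(c, p_n)$ is $c$. Thus the digit of $x_i$ is the lowest nonzero ternary digit of $i - \alpha$. If $\alpha \in \Z$, then $x_\alpha$ is unrestricted. The \emph{standard code} of $p$ has center $0$ and $x_0 = *$.

The center is unique. Indeed, suppose that $\alpha$ and $\alpha'$ are centers and that $\alpha - \alpha'$ has valuation $n$. On the class of $\alpha$ modulo $3^{n+1}$, the digit is constant because $\alpha'$ is a center, and non-constant because $\alpha$ is one.

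It follows that the content is unique, and it is unchanged by shifting $x$. The triples $(\alpha, p, x)$ form a compact, effectively closed set. So the content depends continuously on the code, and the codes whose content lies in a given effectively closed set form an effectively closed subshift. Write $B = B_{\{0,1\}}$.

\begin{lemma}
\label{lem:Comparison}
Let $\Theta \subset C \times C$ be effectively closed. There are a nearest-neighbor $\Z^2$-SFT $X_\Theta$ and maps $\lambda, \mu$ from its alphabet to $B$ with the following properties.
\begin{enumerate}
\item[(a)] For $w \in X_\Theta$, the sequences $(\lambda(w_{i,0}))_i$ and $(\mu(w_{0,j}))_j$ are codes, and their contents form a pair in $\Theta$.
\item[(b)] Let $(p,q) \in \Theta$, and let $x$ and $y$ be arbitrary shifts of the standard codes of $p$ and $q$. Then some $w \in X_\Theta$ has $\lambda(w_{i,j}) = x_i$ and $\mu(w_{i,j}) = y_j$ for all $i, j$.
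\end{enumerate}
\end{lemma}

\begin{proof}
The idea is to write both $p$ and $q$ horizontally, and to compare $q$ with a vertical copy. The comparison is made at places where $i$ and $j$ have the same valuation, and these are recognized from the digits of $i$, $j$ and $i+j$. (Lowest nonzero digits are used in a related way in \cite{GrTa24}.)

Consider the configurations $(i,j) \mapsto (\hat x_i, y_j, z_{i+j})$, where $\hat x$ is a code over $\{0,1\}^2$ with content $(p,q) \in \Theta$, and $y, z \in B^\Z$ are arbitrary codes. By three applications of Theorem~\ref{thm:Simulation}, they form a sofic shift. Add the following rule:
\begin{quote}
if $\hat x_i$ and $y_j$ both have digit $c$, and $z_{i+j}$ has digit $3-c$, then the second bit of $\hat x_i$ equals the bit of $y_j$.
\end{quote}
Let $X_\Theta$ be a nearest-neighbor SFT that maps letter-to-letter onto the result. The map $\lambda$ reads $\hat x_i$ without its second bit, and $\mu$ reads $y_j$.

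For (a), let $q'$ be the content of $y$. We must show that $q_n = q'_n$ for each $n$. Let $\alpha, \beta, \zeta$ be the centers of $\hat x, y, z$, and put $\delta = \alpha + \beta - \zeta$. For $c \in \{1,2\}$, consider all pairs
\[ i \equiv \alpha + c3^n, \qquad j \equiv \beta + c3^n \pmod{3^{n+1}}. \]
Their sums are all the integers $k$ with $k - \zeta \equiv \delta + 2c3^n \bmod 3^{n+1}$. It suffices to choose $c$ and such a $k$ so that $z_k$ has digit $3-c$. There are three cases.
\begin{itemize}
\item If $\delta \not\equiv 0 \bmod 3^n$, the digit of $z_k$ is the lowest nonzero digit of $\delta$, whatever $c$ and $k$ are. Choose $c$ accordingly.
\item If $\delta \equiv 0 \bmod 3^{n+1}$, the digit is $2c \equiv 3-c \bmod 3$ for either $c$.
\item If $\delta \equiv e3^n \bmod 3^{n+1}$ with $e \in \{1,2\}$, take $c = e$. Then $k$ ranges over the class of $\zeta$ modulo $3^{n+1}$, on which both digits occur.
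\end{itemize}

For (b), after translating the plane we may assume that $x$ and $y$ are standard. Take $\hat x$ to be the standard code of $(p,q)$, and $z$ to be any standard code. If nonzero integers $i, j$ have the same digit $c$ and different valuations, then $i+j$ also has digit $c$. So the rule only applies when $i$ and $j$ have a common valuation $n$, and then both bits equal $q_n$.
\end{proof}

\subsection{The register lemma}

We now place copies of $X_\Theta$ in a group $G$. A \emph{network} on $G$ consists of finitely many registers and finitely many links, with each register occurring in some link.
\begin{itemize}
\item A \emph{register} $v$ comes with two commuting subgroups $H_v, K_v \leq G$ that intersect trivially, where $H_v$ is infinite and finitely generated.
\item A \emph{link} is a tuple $(u,v,t,\Theta)$. Here $u$ and $v$ are registers, $\Theta \subset C \times C$ is effectively closed, and $t \in G$ satisfies
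\[ t^{-1}H_v t \leq K_u \quad \mbox{and} \quad tH_u t^{-1} \leq K_v. \]
\end{itemize}
A \emph{solution} is a family of maps $f_v : G \to C$, one for each register, such that $(f_u(g), f_v(tg)) \in \Theta$ for every link $(u,v,t,\Theta)$ and every $g \in G$. It is \emph{flat} if each $f_v$ is constant on every coset $H_vK_v g$.

\begin{lemma}
\label{lem:Registers}
For every network there are an SFT $Y$ on $G$ and continuous maps $\pi_v : Y \to C$ with the following properties. For every $y \in Y$, the maps $f_v(g) = \pi_v(gy)$ form a solution. Every flat solution arises in this way.
\end{lemma}

\begin{proof}
The idea is to write $f_v$ along paths in the cosets of $H_v$. The paths of two linked registers span grids, as in \cite{Je15b,Ba19}, and we tile these grids by $X_\Theta$.

For each $v$, take $A_v \subset H_v$ and $\tau_v$ from Seward's theorem. At a cell $g$, a configuration carries an \emph{arrow} $a_v(g) \in A_v$ and a symbol $b_v(g) \in B$ for each register $v$. It also carries a \emph{tile}, meaning a letter of $X_\Theta$, for each link. Put $\varphi_v(g) = a_v(g)g$. The first two rules are:
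\begin{enumerate}
\item[(R1)] Each $g$ has exactly one preimage under each $\varphi_v$.
\item[(R2)] For each link $(u,v,t,\Theta)$, the map $a_u$ is invariant under left multiplication by $t^{-1}A_v t$, and $a_v$ is invariant under left multiplication by $tA_u t^{-1}$.
\end{enumerate}

Fix a link. Write $\varphi = \varphi_u$ and $\psi(g) = t^{-1}\varphi_v(tg)$, so that $\psi(g) = a'(g)g$ with $a'(g) = t^{-1}a_v(tg)t \in K_u$. By (R2) we have $a_u(\psi(g)) = a_u(g)$ and $a'(\varphi(g)) = a'(g)$. Since $H_u$ and $K_u$ commute,
\[ \varphi\psi(g) = a_u(g)a'(g)g = a'(g)a_u(g)g = \psi\varphi(g). \]
Thus the bijections $\varphi$ and $\psi$ define an action of $\Z^2$ on $G$. The last rule concerns the tiles of this link:
\begin{enumerate}
\item[(R3)] The tiles at $g$ and $\varphi(g)$ form an allowed horizontal pair, and those at $g$ and $\psi(g)$ form an allowed vertical pair. The tile at $g$ is sent to $b_u(g)$ by $\lambda$, and to $b_v(tg)$ by $\mu$.
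\end{enumerate}
All three rules are local. Let $Y$ be the SFT they define.

In a point of $Y$, the tiles at the cells $\varphi^i\psi^j(g)$ form a point of $X_\Theta$, whether or not these cells are distinct. We have $t\psi^j(g) = \varphi_v^j(tg)$. So by Lemma~\ref{lem:Comparison}(a), the sequences $(b_u(\varphi_u^i(g)))_i$ and $(b_v(\varphi_v^j(tg)))_j$ are codes whose contents form a pair in $\Theta$. Define $\pi_v(y)$ as the content of $(b_v(\varphi_v^i(1)))_i$. This map is continuous, and $\pi_v(gy)$ is the content of $(b_v(\varphi_v^i(g)))_i$. The first claim follows.

Now let $(f_v)$ be a flat solution. For each $v$, choose representatives $r$ for the cosets $H_vK_v r$. Every element of $G$ is then uniquely of the form $hkr$ with $h \in H_v$ and $k \in K_v$. Since the orbits of $\tau_v$ are infinite, there is a map $m_v : H_v \to \Z$ with $m_v(\tau_v(h)) = m_v(h) + 1$. Set $a_v(hkr) = \tau_v(h)h^{-1}$, and let $b_v(hkr)$ be the symbol at position $m_v(h)$ of the standard code of $f_v(r)$. Then $\varphi_v(hkr) = \tau_v(h)kr$, and both $a_v$ and $b_v$ are invariant under left multiplication by $K_v$. This gives (R1) and (R2).

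For each link, the action of $\Z^2$ is now free. Indeed, if $\varphi^i(g) = \psi^j(g)$, then $\varphi^i(g)g^{-1} \in H_u \cap K_u$ is trivial. Both $\varphi$ and $\psi$ have only infinite orbits, so $i = j = 0$. The invariance under $K_u$ and $K_v$ gives
\[ b_u(\varphi^i\psi^j(g)) = b_u(\varphi_u^i(g)), \qquad b_v(t\varphi^i\psi^j(g)) = b_v(\varphi_v^j(tg)). \]
These are shifts of the standard codes of $f_u(g)$ and $f_v(tg)$. By Lemma~\ref{lem:Comparison}(b), each $\Z^2$-orbit can be tiled so that (R3) holds.
\end{proof}

\section{The subshift $Y$ is nonempty}
\label{sec:Nonempty}

In this section and the next, $G$ acts faithfully on a set $\Omega$ and has separated subgroups $W_1, \ldots, W_n$, where $n \geq 2$. We assume that $G$ satisfies (J), with c.e.\ set $\Enum$.

Since the action need not be computable, we work with formal names for subsets of $\Omega$. Let $\Bool$ be the free Boolean algebra on the symbols
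\[ w e_i \quad \mbox{and} \quad w V_{\gamma,k} \qquad (w, \gamma \in \Free, \;\; 1 \leq i \leq n, \;\; 1 \leq k \leq 3). \]
We use set notation for its operations, and write $\triangle$ for symmetric difference. The group $\Free$ acts on $\Bool$ by multiplying $w$ on the left. Equality, the operations and the action are all computable. Put
\[ V_\gamma = V_{\gamma,1} \cup V_{\gamma,2} \cup V_{\gamma,3}, \qquad E_i = e_i \setminus (e_1 \cup \cdots \cup e_{i-1}), \]
and let $E_0$ be the complement of $E_1 \cup \cdots \cup E_n$. For $J \subset \{1, \ldots, n\}$, let $\Bool_J$ consist of the elements that are disjoint from $E_j$ for all $j \in J$.

The reader should think of $E_i$ as $S \cdot \supp W_i$, and of $V_\gamma$ as the support of $\gamma$. In the next definition, $I$ lists the names of the empty set, and $P \preceq Q$ says that the first point of $P$ comes no later than that of $Q$.

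\begin{definition}
A \emph{$J$-record} is a pair $(I, \preceq)$, with $I \subset \Bool$ and ${\preceq} \subset \Bool_J \times \Bool_J$, that satisfies the following axioms.
\begin{enumerate}
\item[\textup{(A1)}] $I$ is an $\Free$-invariant ideal. It contains $\gamma V_\gamma \triangle V_\gamma$ and $\gamma V_{\gamma,k} \cap V_{\gamma,k}$ for all $\gamma$ and $k$.
\item[\textup{(A2)}] If $(\gamma, D) \in \Enum$ and $V_\delta \in I$ for all $\delta \in D$, then $V_\gamma \notin I$.
\item[\textup{(A3)}] The relation $\preceq$ is a total preorder on $\Bool_J$.
\item[\textup{(A4)}] If $P, Q_1, \ldots, Q_r \in \Bool_J$ satisfy $P \notin I$ and $P \setminus (Q_1 \cup \cdots \cup Q_r) \in I$, then $Q_l \preceq P$ for some $l$.
\item[\textup{(A5)}] If $P \preceq Q \preceq P$ and $P \notin I$, then $P \cap Q \notin I$.
\end{enumerate}
\end{definition}

We identify a pair $(I, \preceq)$ with a point of $C$, by listing its membership bits in a computable order. Every instance of an axiom involves finitely many bits, and the instances can be enumerated. So the $J$-records form an effectively closed set.

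Our network has a register $(J,i)$ for each $J \subset \{1, \ldots, n\}$ with $|J| \geq 2$ and each $i \in J$. Its subgroups are
\[ H_{(J,i)} = W_i, \qquad K_{(J,i)} = \langle sW_js^{-1} : s \in S, \; j \in J \setminus \{i\} \rangle. \]
Their supports are disjoint, so they commute and intersect trivially.

There is a link $((J,i), (J',j), s, \Theta)$ whenever $s \in S$ and $i, j$ are distinct elements of $J \cap J'$. The two required inclusions of subgroups hold because $S$ is symmetric. The set $\Theta$ consists of the pairs formed by a $J$-record $(I, \preceq)$ and a $J'$-record $(I', \preceq')$ such that $I = I'$ and
\begin{equation}
\label{eq:Link}
P \preceq Q \iff sP \preceq' sQ \qquad \mbox{whenever } P, Q \in \Bool_J \mbox{ and } sP, sQ \in \Bool_{J'}.
\end{equation}
It is effectively closed. Let $Y$ be the SFT that Lemma~\ref{lem:Registers} gives for this network.

\begin{lemma}
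\label{lem:Nonempty}
The network has a flat solution, so $Y$ is nonempty.
\end{lemma}

\begin{proof}
Each nontrivial cycle of a permutation, finite or infinite, can be properly colored with three colors. So for each word $\gamma$, we can partition $\supp \gamma$ into three sets, each disjoint from its image under $\gamma$. Let $\iota$ be the $\Free$-equivariant homomorphism from $\Bool$ to the algebra of subsets of $\Omega$ that sends $V_{\gamma,1}, V_{\gamma,2}, V_{\gamma,3}$ to these sets, and $e_i$ to $S \cdot \supp W_i$. By separation, $\iota(E_i) = S \cdot \supp W_i$ for $i \geq 1$.

Put $I = \ker \iota$. Then (A1) holds. Since the action is faithful, $V_\gamma \in I$ if and only if $\gamma \in N$. So (A2) holds by the choice of $\Enum$.

Fix a well-order on $\Omega$, with the convention that $\min \emptyset$ is larger than every point. For $g \in G$, define
\[ P \preceq_g Q \iff \min g^{-1}\iota(P) \leq \min g^{-1}\iota(Q). \]
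Let $f_{(J,i)}(g)$ consist of $I$ and the restriction of $\preceq_g$ to $\Bool_J$. Axiom (A3) is clear. For (A4), the first point of $g^{-1}\iota(P)$ belongs to some $g^{-1}\iota(Q_l)$. For (A5), two nonempty sets with the same first point intersect. Condition \eqref{eq:Link} holds between $g$ and $sg$, because $(sg)^{-1}\iota(sP) = g^{-1}\iota(P)$.

Finally, an element $h \in H_{(J,i)}K_{(J,i)}$ is supported in $\bigcup_{j \in J} \iota(E_j)$. It therefore fixes $\iota(P)$ pointwise for every $P \in \Bool_J$. Thus $\preceq_{hg}$ and $\preceq_g$ agree on $\Bool_J$, and the solution is flat.
\end{proof}

\section{The subshift $Y$ is strongly aperiodic}
\label{sec:Free}

Fix $y \in Y$, and consider the solution $f_v(g) = \pi_v(gy)$. We call $f_v(g)$ the \emph{record of $v$ at $g$}. These records need not come from $\Omega$, so we may use only the axioms and the links.

Call a family of elements of $\Bool$ \emph{visible} if it is contained in $\Bool_J$ for some $J$ with $|J| \geq 2$.

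\begin{lemma}
\label{lem:Gluing}
\begin{enumerate}
\item[(a)] All records, at all elements of $G$, have the same ideal $I$.
\item[(b)] Suppose $\{P,Q\}$ is visible. Then all records at $g$ that compare $P$ and $Q$ agree on whether $P \preceq Q$. We write $P \preceq_g Q$ when it holds.
\item[(c)] If $s \in S$ and $\{P, Q, sP, sQ\}$ is visible, then $P \preceq_g Q$ if and only if $sP \preceq_{sg} sQ$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the links with $s = 1$. If $J \subset J^*$, then $(J,i)$ is linked to $(J^*, j)$ for any $j \in J \setminus \{i\}$, and the registers $(J^*, j)$ are all linked to one another.

Taking $J^* = \{1, \ldots, n\}$ shows that all records at $g$ have the same ideal. The links with general $s$ show that the ideals at $g$ and $sg$ agree, which gives (a). For (b), let $J^*$ be the set of all $j \geq 1$ such that $P \cup Q$ is disjoint from $E_j$, and apply \eqref{eq:Link}. For (c), choose $J$ with $|J| \geq 2$ such that $\Bool_J$ contains the four elements. Then apply \eqref{eq:Link} to the link from $(J,i)$ to $(J,j)$ along $s$, for distinct $i, j \in J$.
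\end{proof}

Call $P \in \Bool$ \emph{small} if $P \subset E_a$ for some $a \in \{0, \ldots, n\}$. When $n = 6$, any four small elements form a visible family. In that case $\preceq_g$ is a total preorder on the set of all small elements, since totality and transitivity involve at most three elements at a time.

\begin{lemma}
\label{lem:Period}
Let $n = 6$. If a word $\gamma$ satisfies $\gamma y = y$, then $V_\gamma \in I$.
\end{lemma}

\begin{proof}
The idea is that a permutation which preserves a well-order cannot move the first point of its own support. We run this argument on a fine partition of $V_\gamma$.

Suppose $V_\gamma \notin I$. Write $\gamma = s_\ell \cdots s_1$ with $s_m \in S$, and put $\gamma_m = s_m \cdots s_1$, with $\gamma_0 = 1$. Consider the finite subalgebra of $\Bool$ generated by the three elements $V_{\gamma,k}$ and all elements $\gamma_m^{-1}E_a$. Let $P_1, \ldots, P_r$ be those of its atoms that are contained in $V_\gamma$ and do not belong to $I$. Then $r \geq 1$, every $\gamma_m P_l$ is small, and every $P_l$ is contained in some $V_{\gamma,k}$. By (A1), no $\gamma P_l$ belongs to $I$, and
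\begin{equation}
\label{eq:Cover}
(P_1 \cup \cdots \cup P_r) \,\triangle\, (\gamma P_1 \cup \cdots \cup \gamma P_r) \in I.
\end{equation}

Since $\gamma y = y$, the records at $\gamma$ equal those at $1$. Write $\preceq$ for the common preorder ${\preceq_1} = {\preceq_\gamma}$ on small elements. Number the atoms so that $P_1 \preceq P_l$ for all $l$. Applying Lemma~\ref{lem:Gluing}(c) once for each letter of $\gamma$, we get $\gamma P_1 \preceq \gamma P_l$ for all $l$.

Let $E_a$ contain $\gamma P_1$. By \eqref{eq:Cover}, the elements $P_l$ cover $\gamma P_1$ modulo $I$. Those not contained in $E_a$ are disjoint from $E_a$, so they can be omitted. The others form a visible family together with $\gamma P_1$. Hence (A4) gives $P_l \preceq \gamma P_1$ for some $l$.

The same argument, with the two families exchanged, gives $\gamma P_{l'} \preceq P_1$ for some $l'$. Altogether,
\[ P_1 \preceq P_l \preceq \gamma P_1 \preceq \gamma P_{l'} \preceq P_1. \]
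By (A5), $P_1 \cap \gamma P_1 \notin I$. But this element is contained in $V_{\gamma,k} \cap \gamma V_{\gamma,k}$ for some $k$, which contradicts (A1).
\end{proof}

\begin{theorem}
\label{thm:Separated}
Let $G$ be a finitely generated group that has six separated subgroups in some faithful action on a set. Then $G$ admits a strongly aperiodic SFT if and only if it satisfies \textup{(J)}.
\end{theorem}

\begin{proof}
Necessity is Lemma~\ref{lem:Necessary}. For sufficiency, the SFT $Y$ is nonempty by Lemma~\ref{lem:Nonempty}. Let $y \in Y$, and let $I$ be its ideal.

Every word $\delta \in N$ fixes $y$, because it is the identity in $G$. So Lemma~\ref{lem:Period} gives $V_\delta \in I$ for all $\delta \in N$. This is how the relations of $G$ become available to the SFT.

Now let $\gamma \notin N$. By (J), there is $D \subset N$ with $(\gamma, D) \in \Enum$. Then $V_\gamma \notin I$ by (A2), and so $\gamma y \neq y$ by Lemma~\ref{lem:Period}.
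\end{proof}

Together with Lemma~\ref{lem:FindSeparated}, this proves Theorem~\ref{thm:Main}. In a direct product three subgroups suffice, because nothing moves from one support to another.

\begin{proof}[Proof of Theorem~\ref{thm:Products}]
Necessity is again Lemma~\ref{lem:Necessary}. Suppose that $G = G_1 \times G_2 \times G_3$ satisfies (J). Let it act on $\Omega = G_1 \sqcup G_2 \sqcup G_3$, with each factor translating its own copy and fixing the other two. The subgroups $W_i = G_i$ are separated.

Carry out the construction with $n = 3$, and add to (A1) the requirement that $I$ contain $E_0$ and all elements $wE_i \triangle E_i$. The solution in Lemma~\ref{lem:Nonempty} meets this requirement, and Lemma~\ref{lem:Gluing} is unaffected.

We check that Lemma~\ref{lem:Period} still holds. If $V_\gamma \notin I$, then $V' = V_\gamma \cap E_i \notin I$ for some $i \geq 1$, and $\gamma V' \triangle V' \in I$. Use only those atoms $P_l$ that are contained in $V'$. Then \eqref{eq:Cover} still holds. Each $\gamma_m P_l$ is small, lies outside $I$, and is contained in $E_i$ modulo $I$. It is therefore contained in $E_i$. So all the elements compared in that proof lie in $\Bool_J$ for $J = \{1,2,3\} \setminus \{i\}$, and they form a visible family.

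The rest of that proof, and the proof of Theorem~\ref{thm:Separated}, apply unchanged.
\end{proof}

\section{Condition (J) is often automatic}
\label{sec:Automatic}

We give two criteria for (J). The first is a relative form of Kuznetsov's classical argument for simple groups. See \cite{Ta26} for the related case of recursively presented just infinite groups.

\begin{lemma}
\label{lem:JustNon}
Let $G$ be finitely generated and not virtually abelian. If all proper quotients of $G$ are virtually abelian, then $G$ satisfies \textup{(J)}.
\end{lemma}

\begin{proof}
Let $\Enum$ consist of the pairs $(\gamma, D)$ such that the quotient of $\Free$ by the relators $D \cup \{\gamma\}$ is virtually abelian. This set is c.e. Indeed, one can search for a homomorphism from this quotient to a finite group, together with derivations showing that the Schreier generators of its kernel commute.

If $\gamma \in N$ and $D \subset N$, then the quotient maps onto $G$, so $(\gamma, D) \notin \Enum$. If $\gamma \notin N$, then the relators $N \cup \{\gamma\}$ define a finitely generated virtually abelian group. This group is finitely presented, so it is already defined by $D \cup \{\gamma\}$ for some finite $D \subset N$.
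\end{proof}

\begin{lemma}
\label{lem:Oracle}
Suppose $N$ is decidable with an oracle $X \subset \N$. Suppose also that there are computable sequences of words $(u_m)$ and $(u'_m)$ such that
\[ m \in X \iff u_m \in N, \qquad m \notin X \iff u'_m \in N. \]
Then $G$ satisfies \textup{(J)}.
\end{lemma}

\begin{proof}
Run the oracle algorithm on each word $\gamma$, with each finite sequence of hypothetical oracle answers. Whenever it declares that $\gamma \notin N$, enumerate $(\gamma, D)$. Here $D$ contains $u_m$ for each answer ``$m \in X$'' and $u'_m$ for each answer ``$m \notin X$''. We have $D \subset N$ exactly when all the answers were correct.
\end{proof}

We now prove the three parts of Theorem~\ref{thm:Unconditional}.

A \emph{branch group} is a group acting faithfully and level-transitively on an infinite, locally finite rooted tree in which each vertex has at least two children, such that for each level the product of the rigid stabilizers of its vertices has finite index. Every proper quotient of a branch group is virtually abelian \cite{Gr00}.

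\begin{lemma}
Every finitely generated branch group $G$ admits a strongly aperiodic SFT.
\end{lemma}

\begin{proof}
The rigid stabilizers of the vertices of a level are conjugate, and their direct product is infinite and finitely generated. So each of them is infinite and finitely generated. Hence Theorem~\ref{thm:Main} applies to the action on the boundary of the tree.

By Lemma~\ref{lem:JustNon}, it remains to see that no subgroup $H$ of finite index is abelian. Some $g \in H$ moves a vertex $v$, and $H$ contains a nontrivial element $h$ of the rigid stabilizer of $v$. The elements $h$ and $ghg^{-1}$ have disjoint supports, so $g$ and $h$ do not commute.
\end{proof}

Let $\Omega$ be an infinite minimal subshift on a finitely generated group $\Gamma$. Suppose $V \subset \Omega$ is clopen, $g, h \in \Gamma$, and the sets $V, gV, hV$ are pairwise disjoint. The associated \emph{$3$-cycle} acts as $g$ on $V$, as $hg^{-1}$ on $gV$, as $h^{-1}$ on $hV$, and trivially elsewhere. The \emph{alternating full group} $\mathsf{A}(\Gamma, \Omega)$ is generated by all $3$-cycles. Nekrashevych \cite{Ne19} proved that it is simple and finitely generated.

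\begin{lemma}
The group $\mathsf{A}(\Gamma, \Omega)$ admits a strongly aperiodic SFT.
\end{lemma}

\begin{proof}
Let $O \subset \Omega$ be nonempty and open. Every orbit meets every nonempty open set in infinitely many points. So there are a nonempty clopen set $U$ and elements $h_1, h_2 \in \Gamma$ such that $U, h_1U, h_2U$ are disjoint subsets of $O$. By minimality and compactness, there is $r$ such that every point can be moved into $U$ by an element of length at most $r$.

For each $g \in \Gamma$ of length at most $2r+1$, put $U_g = U \cap g^{-1}U$. Let $c_g$ be the $3$-cycle associated with $U_g$ and the elements $h_1g$ and $h_2$. These finitely many elements are supported in $O$, and $c_1^{-1}c_g$ agrees with $g$ on $U_g$.

Any two points of $U$ in the same $\Gamma$-orbit are joined by a chain of points of $U$ with steps of length at most $2r+1$. To see this, join them by a path of generators and move each intermediate point into $U$. So the group generated by the $c_g$ has an infinite orbit, and the rigid stabilizer of $O$ is not locally finite.

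In particular $\mathsf{A}(\Gamma, \Omega)$ is infinite. Being simple, it satisfies (J) by Lemma~\ref{lem:JustNon}, and Theorem~\ref{thm:Main} applies.
\end{proof}

\begin{lemma}
\label{lem:Wreath}
Let $L$ and $Q$ be infinite and finitely generated, and let $L$ have decidable word problem. If $L$ is non-abelian, or if $Q$ has decidable word problem, then $L \wr Q$ admits a strongly aperiodic SFT.
\end{lemma}

\begin{proof}
The group $L \wr Q$ acts faithfully on $L \times Q$, and the copy of $L$ at $q$ has support $L \times \{q\}$. Use generators of $Q$ and of the copy of $L$ at the identity. Then the copies of $L$ at six mutually distant elements of $Q$ are separated. By Theorem~\ref{thm:Separated}, it suffices to verify (J).

The word problem of $L \wr Q$ is decidable with the word problem of $Q$ as an oracle. This settles the case where the latter is decidable. Otherwise, choose $a, b \in L$ that do not commute. A word $q$ in the generators of $Q$ is trivial in $Q$ if and only if $q \in N$. It is nontrivial in $Q$ if and only if $[a, qbq^{-1}] \in N$. So Lemma~\ref{lem:Oracle} applies.
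\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Examples}]
The groups $F$ and $T$ have decidable word problem. In their actions on the interval and the circle, every open interval supports an element of infinite order \cite{CaFlPa96}. The Basilica group is torsion-free, and all its rigid stabilizers on the boundary of the binary tree are nontrivial \cite{GrZu02}. It is generated by a finite automaton, so its word problem is decidable. Theorem~\ref{thm:Main} applies to these three groups, and Lemma~\ref{lem:Wreath} applies to $\Z \wr \Z$.
\end{proof}

\section{Strong aperiodicity is not a geometric property}
\label{sec:Geometry}

The idea is to hide an oracle in a central subgroup of order two, where the unlabeled Cayley graph does not record it. We use a construction that goes back to P.~Hall \cite{Ha54}.

Let $U$ and $Z$ be vector spaces over $\Z/2\Z$, with bases $(x_i)_{i \in \Z}$ and $(z_m)_{m \geq 1}$. Define a bilinear map $\beta : U \times U \to Z$ by $\beta(x_i, x_j) = z_{j-i}$ if $i < j$, and $\beta(x_i, x_j) = 0$ otherwise. Then $U \times Z$ is a group under
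\[ (u,z)(u',z') = (u + u', \; z + z' + \beta(u,u')). \]
The shift $x_i \mapsto x_{i+1}$ preserves $\beta$, so it defines an automorphism of this group that fixes $Z$ pointwise. Let $\mathcal{H}$ be the corresponding semidirect product with $\Z$.

The commutator of $(x_0, 0)$ and $(x_m, 0)$ is $z_m$, so $\mathcal{H}$ is generated by $(x_0,0)$ and the shift. It is solvable, and the value of a word in it is computable. The subgroup $Z$ is central, and $\Lambda = \mathcal{H}/Z$ is the lamplighter group.

\begin{proof}[Proof of Theorem~\ref{thm:NotGeometric}]
Let $X$ be a c.e.\ undecidable set of positive integers. Let $\chi : Z \to \Z/2\Z$ be the linear map with $\chi(z_m) = 1$ exactly when $m \in X$. Put
\[ M = \mathcal{H}/\langle z_m : m \in X \rangle, \qquad \Lambda_X = \mathcal{H}/\ker \chi, \]
and consider the solvable groups
\[ G_1 = M \times \Lambda_X \times \Z, \qquad G_2 = M \times \Lambda \times \Z \times \Z/2\Z. \]

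The word problem of $G_1$ is decidable with oracle $X$. Fix $m_0 \in X$. In $\Lambda_X$, the element $z_m$ is trivial exactly when $m \notin X$, and $z_m z_{m_0}$ is trivial exactly when $m \in X$. So $G_1$ satisfies (J) by Lemma~\ref{lem:Oracle}. By Theorem~\ref{thm:Products}, it admits a strongly aperiodic SFT.

A word is trivial in $M$ exactly when its value in $\mathcal{H}$ is a sum of basis vectors $z_m$ with $m \in X$. So the word problem of $G_2$ is c.e.\ and undecidable, and $G_2$ does not satisfy (J). By Lemma~\ref{lem:Necessary}, it admits no strongly aperiodic SFT.

Both groups map onto $M \times \Lambda \times \Z$ with a kernel of order two. Fix a finite symmetric generating set of this quotient that contains the identity. Generate each $G_i$ by the nontrivial elements of its full preimage. Two distinct elements of $G_i$ are then adjacent exactly when their images are equal or adjacent. Hence any bijection $G_1 \to G_2$ that respects the two projections is an isomorphism of Cayley graphs.
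\end{proof}

\end{document}
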